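\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{On a conjecture of Barker and Larman}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Barker and Larman conjectured that a convex body containing the unit ball in its interior is determined by the volumes of its sections by the hyperplanes tangent to the ball. We disprove the conjecture in dimensions two and four. The planar counterexamples are smooth, have positive curvature and different areas, and may be taken centrally symmetric and arbitrarily close to any larger concentric disc. They exist for every rotation number not excluded by a parity argument. The proof views the chord condition as a timestepping scheme that reflects one variable at each step. Once an alternating sign is removed, as in the analysis of the Hug integrator, the scheme approximates a Hamiltonian system, two of whose invariant curves suggest the two bodies. We then eliminate exactly the splitting of separatrices that the discretization introduces.
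\end{abstract}

\section{Introduction}

Geometric tomography studies how much of a convex body can be recovered from its sections and projections \cite{Gardner}. An origin-symmetric convex body in \(\R^d\) is determined by the volumes of its central hyperplane sections, but a general convex body is not. Barker and Larman \cite{BL} proposed to dispense with symmetry by moving the hyperplanes away from the origin. They conjectured that two convex bodies containing the unit ball in their interiors coincide if their sections by each hyperplane tangent to the ball have the same \((d-1)\)-dimensional volume. For \(d=2\), the data are the lengths of the chords tangent to the unit circle.

Several cases of the conjecture are known to hold. In the plane it is true when one of the bodies is a disc centred at the origin \cite{Santalo,BL}. It is true when both bodies are polygons \cite{XMC} or, in any dimension, polytopes \cite{Yaskin}. Yaskin and Zhang \cite{YZ} proved that planar bodies are determined by the chords tangent to \emph{two} discs, neither contained in the other. Haddad and Ryabogin \cite{HR} have studied bodies of revolution in \(\R^4\) with sections of constant volume. As far as we know, the conjecture itself had not been decided in any dimension \(d\geq2\).

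Our purpose is to show that it is false for \(d=2\) and \(d=4\). We do not treat other dimensions, nor real-analytic bodies. The guiding idea comes from the analysis by Andrieu and Sanz-Serna \cite{AS} of Hug \cite{LS}, a Markov chain Monte Carlo update that reflects the normal component of a velocity at every step. A Hug step is far from the identity. Nevertheless, after inserting a factor \((-1)^k\), the iterates approximate the solutions of a system of differential equations, and they do so better than expected because the errors of consecutive steps cancel. The chord condition turns out to define an iteration of the same type, and the differential system behind it shows where to look for counterexamples.

The paper is organized as follows. Section~\ref{sec:chord} deals with the discrete problem. Subsection~\ref{sub:results} states the main results, Subsection~\ref{sub:map} recasts the planar problem in terms of invariant curves of a map, and Subsection~\ref{sub:prop} lists properties of that map, including a necessary condition for nonuniqueness. In Section~\ref{sec:ode} we identify the underlying differential system, prove convergence to it and describe its separatrices. These provide two bodies whose chords agree \emph{approximately}. Section~\ref{sec:closing} presents the result that makes the agreement exact and mentions some questions that remain. The proofs are collected in Section~\ref{sec:proofs}.

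\section{The chord map}\label{sec:chord}

\subsection{The problem and the results}\label{sub:results}

We identify the plane with \(\mathbb C\) and denote by \(D\) the closed unit disc. All planar convex bodies below contain \(D\) in their interiors. The line tangent to \(D\) at \(e^{i\theta}\) meets such a body \(K\) in a segment with endpoints
\[
e^{i\theta}\big(1-iq_K(\theta)\big),\qquad e^{i\theta}\big(1+ip_K(\theta)\big),
\]
where \(p_K,q_K\) are positive and continuous. The function \(p_K\) determines \(K\). The \emph{chord function} is \(\ell_K=p_K+q_K\).

Each point outside \(D\) lies on two tangents, which are related by
\begin{equation}\label{eq:two}
e^{i\theta}(1+it)=e^{i\theta'}(1-it),\qquad \theta'=\theta+2\arctan t.
\end{equation}
Thus the chord that follows the one at \(\theta\) is at \(f_K(\theta)=\theta+2\arctan p_K(\theta)\). The map \(f_K\) is an orientation-preserving homeomorphism of the circle. Its rotation number \(\rho(K)\in(0,1/2)\) will be called the rotation number of \(K\). The disc of radius \(\sec\pi\rho\) centred at the origin has rotation number \(\rho\) and \(p_K\equiv\tan\pi\rho\).

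\begin{theorem}\label{th:plane}
Let \(\rho=j/(2m)\in(0,1/2)\), with \(j,m\) positive integers and \(j\) odd. For each integer \(r\geq2\) and each \(\delta>0\), there are planar convex bodies \(K\), \(L\) such that:
\begin{enumerate}
\item \(\ell_K=\ell_L\), but \(K\) and \(L\) have different areas.
\item Their boundaries are \(C^\infty\) curves of positive curvature.
\item They have rotation number \(\rho\) and are invariant under the rotation by \(2\pi/m\).
\item The functions \(p_K\), \(p_L\) are within \(\delta\) of the constant \(\tan\pi\rho\) in the \(C^r\) norm.
\end{enumerate}
\end{theorem}

When \(m\) is even the bodies are origin-symmetric, and the corresponding radii \(\sec\pi\rho\) are dense in \((1,\infty)\). Hence every concentric disc of radius greater than one is a \(C^\infty\) limit of origin-symmetric counterexamples, even though the disc itself is determined by its chords.

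\begin{theorem}\label{th:four}
There are two distinct convex bodies of revolution in \(\R^4\), containing the unit ball in their interiors, whose sections by each hyperplane tangent to the ball have the same volume.
\end{theorem}

\subsection{The iteration}\label{sub:map}

Suppose that a chord function \(\ell\) is known, together with one boundary point \(e^{i\theta_0}(1+it_0)\). By \eqref{eq:two}, further boundary points are generated by
\begin{align}
\theta_{k+1}&=\theta_k+2\arctan t_k,\label{eq:it1}\\
t_{k+1}&=\ell(\theta_{k+1})-t_k.\label{eq:it2}
\end{align}
The first formula is a move, and the second is a reflection about \(\ell/2\). For any continuous \(2\pi\)-periodic \(\ell\), we denote by \(T_\ell\) the map of the cylinder \((\R/2\pi\mathbb Z)\times\R\) that performs one step.

\subsection{Properties of the iteration}\label{sub:prop}

\begin{proposition}\label{prop:basic}
Let \(K\), \(L\) be planar convex bodies.
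\begin{enumerate}
\item \(T_\ell\) is a homeomorphism that preserves the measure \(d\theta\,dt\) and reverses orientation.
\item The graph of \(p_K\) is invariant under \(T_\ell\) if and only if \(\ell=\ell_K\). In that case \(T_\ell\) acts on it as \(f_K\).
\item The area of \(K\) is \(\pi+\frac12\int_0^{2\pi}p_K^2\), and \(\int_0^{2\pi}p_K=\frac12\int_0^{2\pi}\ell_K\).
\item If \(K\neq L\) and \(\ell_K=\ell_L\), then \(\rho(K)\) is a rational number whose denominator, in lowest terms, is even.
\end{enumerate}
\end{proposition}

We claim no novelty for this proposition. Iterating chords and using an invariant measure is a classical technique for such problems; see \cite{BL,Gardner,YZ}. Together, Property 4 and Theorem~\ref{th:plane} give a complete answer in terms of the rotation number: \emph{all planar convex bodies with rotation number \(\rho\) are determined by their chord functions if and only if \(\rho\) is irrational or has odd denominator.}

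By Property 2, our task is to find a function \(\ell\) for which \(T_\ell\) has two different invariant graphs that are close to a constant.

\section{The ODE}\label{sec:ode}

Below, \(\epsilon>0\) is a small parameter and
\[
h=\epsilon^2
\]
plays the role of a stepsize. Unless a norm is specified, an \(\cO\) estimate in \(\epsilon\) for a function holds on bounded sets for the function and for each of its derivatives.

\subsection{Scaling near a resonant circle}

Let \(\rho=j/(2m)\) with \(j\) odd, and set \(t_*=\tan\pi\rho\). We use the variables
\[
\phi=-m\theta\in\R/2\pi\mathbb Z,\qquad t=t_*+\epsilon s,
\]
and begin with a chord function of the form
\begin{equation}\label{eq:ell0}
\ell_0=2t_*+\epsilon^2w_2(\phi)+\epsilon^3w_3(\phi),\qquad w_2(\phi+\pi)=w_2(\phi),\quad w_3(\phi+\pi)=-w_3(\phi).
\end{equation}
Since \(j\) is odd, \eqref{eq:it1}--\eqref{eq:it2} becomes the map \(T\) given by
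\begin{equation}\label{eq:T}
\phi_{k+1}=\phi_k+\pi+\psi(\epsilon s_k),\qquad s_{k+1}=-s_k+\epsilon w_2(\phi_{k+1})+\epsilon^2w_3(\phi_{k+1}).
\end{equation}
Here \(\psi(z)=-2m\big(\arctan(t_*+z)-\arctan t_*\big)\) has the Taylor expansion \(\psi_1z+\psi_2z^2+\cdots\), with
\[
\psi_1=-\frac{2m}{1+t_*^2}\neq0,\qquad \psi_2=\frac{2mt_*}{(1+t_*^2)^2}>0.
\]
As \(\epsilon\to0\), \(T\) tends to the involution \((\phi,s)\mapsto(\phi+\pi,-s)\).

\subsection{The limiting system}

Consider the three functions
\[
\sigma_1=2\sin\phi-\cos\phi,\qquad \sigma_2=-\sin\phi-\cos\phi,\qquad \sigma_3=2\cos\phi-\sin\phi.
\]
They add up to zero, so that
\[
(s-\sigma_1)(s-\sigma_2)(s-\sigma_3)=s^3+E_2(\phi)s-E_3(\phi).
\]
Under \(\phi\mapsto\phi+\pi\), the \(\sigma_i\) and \(E_3\) change sign, while \(E_2\) is unchanged. For a smooth function \(A(\phi)>0\), we introduce the system
\begin{equation}\label{eq:ode}
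\dot\phi=\partial_s\cH,\qquad \dot s=-\partial_\phi\cH,\qquad \cH=A(\phi)(s-\sigma_1)(s-\sigma_2)(s-\sigma_3).
\end{equation}
Its vector field is denoted by \(X\) and its flow by \(\varphi^\tau\). In the planar problem \(A\) is constant; a variable \(A\) is needed in dimension four.

\subsection{The map as a discretization of the system}

A family of smooth maps \(\Phi\), depending on \(\epsilon\), will be called \emph{consistent} with \eqref{eq:ode} if
\begin{equation}\label{eq:cons}
\Phi=\id+hX+\cO(h\epsilon).
\end{equation}
The map \(T\) is not of this form, but following \cite{AS} we may take its steps in pairs.

\begin{theorem}\label{th:cons}\emph{(Consistency of the double step.)}
Choose \(w_2=\frac{2\psi_2}{3\psi_1}E_2\) and \(w_3=\frac{\psi_2}{3}E_3'\) in \eqref{eq:ell0}. Then \(\Phi=T^2\) preserves \(d\phi\wedge ds\) and is consistent with \eqref{eq:ode}, with \(A=2\psi_2/3\).
\end{theorem}

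The following facts on consistent maps are standard; compare \cite{FS}.

\begin{theorem}\label{th:conv}\emph{(Convergence.)}
Let \(\Phi\) be consistent with \eqref{eq:ode}.
\begin{enumerate}
\item For \(nh\) bounded, \(\Phi^n=\varphi^{nh}+\cO(\epsilon)\) near each compact set whose trajectories remain in the domain during that time.
\item In a fixed neighbourhood of a saddle of \eqref{eq:ode}, \(\Phi\) has exactly one fixed point. It is hyperbolic and at distance \(\cO(\epsilon)\) from the saddle. Each compact arc through the saddle in its stable or unstable manifold is \(\cO(\epsilon)\)-close, with all derivatives, to an arc through the fixed point in the corresponding manifold of \(\Phi\).
\end{enumerate}
\end{theorem}

In terms of the original iterates \eqref{eq:T}, these results say that, for \(kh\) bounded,
\begin{equation}\label{eq:ansatz}
\phi_k=k\pi+\phi(kh/2)+\cO(\epsilon),\qquad s_k=(-1)^ks(kh/2)+\cO(\epsilon),
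\end{equation}
where \((\phi(\cdot),s(\cdot))\) solves \eqref{eq:ode}. This is the counterpart of the alternating ansatz in \cite{AS}. The leading terms in \eqref{eq:ansatz} leave a residual of order \(\epsilon\) in each of the \(\cO(\epsilon^{-2})\) steps, so the estimate depends entirely on cancellation between consecutive steps. The same cancellation removes the term linear in \(s\) from the drift of \(\phi\). This is why \(\cH\) is cubic in \(s\), and why it can have several zero curves with the alternating symmetry.

\subsection{Dynamics}\label{sub:dyn}

The graphs of \(\sigma_1\) and \(\sigma_2\) lie in \(\{\cH=0\}\) and are invariant under \eqref{eq:ode}. On them the motion is \(\dot\phi=a(\phi)\) and \(\dot\phi=b(\phi)\) respectively, where
\begin{equation}\label{eq:ab}
a=9A\sin\phi\,(\sin\phi-\cos\phi),\qquad b=9A\sin\phi\cos\phi.
\end{equation}
We shall use three features of this phase portrait.
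\begin{enumerate}
\item The two graphs cross at the saddles \((0,-1)\) and \((\pi,1)\). Near both saddles, \(\sigma_1\) gives the stable manifold and \(\sigma_2\) the unstable manifold.
\item Over \([0,\pi/2)\) the graph of \(\sigma_2\) is a branch of the unstable manifold of \((0,-1)\). Over \((\pi/4,\pi]\) the graph of \(\sigma_1\) is a branch of the stable manifold of \((\pi,1)\).
\item On \((\pi/4,\pi/2)\) both speeds are positive, and their ratio \(b/a=1/(\tan\phi-1)\) takes all positive values.
\end{enumerate}

Each of the two graphs is also invariant under the limiting involution. They therefore suggest two bodies with the same chord function. However, they are made of heteroclinic connections, and a discretization will in general split those.

\section{Closing the separatrices, and future work}\label{sec:closing}

Let \(\Phi\) be consistent with \eqref{eq:ode}. For a function \(g\) with bounded slope, the image under \(\Phi\) of the graph of \(g\) is the graph of a function \(\Phi_*g\). We set
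\[
\cG(g)=g-\Phi_*g,\qquad S_\gamma(\phi,s)=(\phi,s+\gamma(\phi)).
\]
The graph of \(g\) is invariant under \(S_\gamma\circ\Phi\) precisely when \(\gamma=\cG(g)\). It is therefore easy to make \emph{one} graph invariant, a familiar device in the theory of twist maps \cite{Herman}. The difficulty is to find one correction \(\gamma\) that serves for two graphs.

\begin{theorem}\label{th:closing}
Let \(\Phi\) be a family of area-preserving embeddings of a fixed open rectangle containing \([0,\pi]\times[-3,3]\), consistent with \eqref{eq:ode}. Let \(P_0\), \(P_1\) be its fixed points near \((0,-1)\), \((\pi,1)\), and let \(I\) be the closed interval between their abscissae. Fix \(r\geq2\). For all small \(\epsilon\), there are \(g,\tilde g\in C^\infty(I)\) such that:
\begin{enumerate}
\item Both graphs join \(P_0\) to \(P_1\). Near these points, the graph of \(g\) lies in the local stable manifolds and the graph of \(\tilde g\) in the local unstable manifolds.
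\item \(\|g-\sigma_1\|_{C^r}+\|\tilde g-\sigma_2\|_{C^r}=\cO(\epsilon)\).
\item \(\cG(g)=\cG(\tilde g)\) on \(I\).
\end{enumerate}
\end{theorem}

The proof exploits the third feature in Subsection~\ref{sub:dyn}. Repairing one graph by changing \(\gamma\) in a short window damages the other, which is then repaired in a second window, and so on. We place the first window where orbits on one graph take many steps for each step on the other. The damage is then averaged over those steps and reduced, by the mechanism that makes the transfer operator of an expanding map smoothing. This allows us to close the loop by a fixed-point argument.

Some questions are left for future work. Our construction uses cut-off functions in an essential way, and we do not know whether real-analytic planar bodies are determined by their chords. The bodies in Theorem~\ref{th:four} have edges. Finally, the reduction to a planar map is special to dimensions two and four; in other dimensions the corresponding equation for bodies of revolution is nonlocal.

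\section{Proofs}\label{sec:proofs}

\subsection{Proof of Proposition~\ref{prop:basic}}

Property 1 holds because \(T_\ell\) is the composition of a shear and a reflection in the fibres. By \eqref{eq:two}, \(q_K(f_K(\theta))=p_K(\theta)\). The image of the graph of \(p_K\) is thus the graph of \(\ell-q_K\), which gives Property 2.

The map \((\theta,t)\mapsto e^{i\theta}(1+it)\) is a bijection of \(\{t>0\}\) onto the exterior of \(D\), with Jacobian of modulus \(t\). This yields the formula for the area. The shear \eqref{eq:it1} maps \(\{0<t<p_K\}\) onto \(\{0<t<q_K\}\), so \(\int p_K=\int q_K\). This proves Property 3.

For Property 4, let \(\ell=\ell_K=\ell_L\). The graphs of \(p_K\) and \(p_L\) are invariant, and \(T_\ell\) exchanges the regions above and below each of them. Hence it exchanges the open sets \(\{p_L<t<p_K\}\) and \(\{p_K<t<p_L\}\). Their total measure is positive and finite, so each of their components is periodic, with even minimal period. The components lie over disjoint proper arcs of the circle, and \(f_K\) permutes these arcs accordingly. The left endpoint of such an arc is then a periodic point of \(f_K\) of even minimal period. That period is the denominator of \(\rho(K)\).

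\subsection{Proof of Theorem~\ref{th:cons}}

Each step changes the sign of \(d\phi\wedge ds\), so two steps preserve it. Start from \((\phi,s)\) and use the symmetries in \eqref{eq:ell0}. With the \(w_i\) evaluated at \(\phi\),
\[
s_1=-s+\epsilon w_2+\epsilon^2(\psi_1sw_2'-w_3)+\cO(\epsilon^3).
\]
It follows that, modulo \(2\pi\) in \(\phi\),
\begin{align*}
\phi_2&=\phi+\psi(\epsilon s)+\psi(\epsilon s_1)=\phi+\epsilon^2(2\psi_2s^2+\psi_1w_2)+\cO(\epsilon^3),\\
s_2&=-s_1+\epsilon w_2(\phi_2)+\epsilon^2w_3(\phi_2)=s+\epsilon^2(2w_3-\psi_1sw_2')+\cO(\epsilon^3).
\end{align*}
For the stated \(w_2,w_3\), the coefficients of \(\epsilon^2\) are \(A(3s^2+E_2)=\partial_s\cH\) and \(A(E_3'-sE_2')=-\partial_\phi\cH\).

\subsection{Proof of Theorem~\ref{th:conv}}

Differentiating \eqref{eq:cons} shows that the derivatives of \(\Phi^n\), up to any fixed order, obey a one-step method for the variational equations of \eqref{eq:ode} with local error \(\cO(h\epsilon)\). Gronwall's inequality gives Item 1.

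The fixed points are the zeros of \((\Phi-\id)/h=X+\cO(\epsilon)\), so the implicit function theorem and linearization give the first claims in Item 2. The invariant manifolds of the fixed point are also those of \(\Phi^n\), \(n=\lfloor1/h\rfloor\). By Item 1, the family
\[
\varphi^1+\mu\,(\Phi^n-\varphi^1)/\epsilon,\qquad 0\leq\mu\leq\epsilon,
\]
has derivatives with respect to \((\mu,\phi,s)\) bounded uniformly in \(\epsilon\) near the saddle. The local stable and unstable manifolds of a hyperbolic fixed point depend smoothly on parameters \cite{HPS}. Hence they move by \(\cO(\epsilon)\) between \(\mu=0\) and \(\mu=\epsilon\). Any compact arc is reached from a local manifold in bounded time, and Item 1 applies again.

\subsection{Proof of Theorem~\ref{th:closing}}

Let \(N\) be a large number, depending only on \(r\), to be fixed in Step 3. Let \(\phi_1<\phi_2\) be the points of \((\pi/4,\pi/2)\) where \(b/a\) equals \(N\) and \(1\), respectively. Let \(J\subset(\pi/4,\pi/2)\) be a compact interval containing them in its interior. The constants in the \(\cO\) terms may depend on \(N\) and \(r\). Constants denoted by \(C_r\) are independent of \(N\) and \(\epsilon\).

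\paragraph{Preliminaries.}
From \eqref{eq:cons}, for \(g\) with uniformly bounded derivatives,
\[
\cG(g)=h\,\frac{d}{d\phi}\cH(\phi,g(\phi))+\cO(h\epsilon).
\]
In particular,
\begin{equation}\label{eq:Gsmall}
\cG(g)=\cO(h\epsilon)\quad\text{if}\quad g=\sigma_1+\cO(\epsilon)\ \text{ or }\ g=\sigma_2+\cO(\epsilon).
\end{equation}

Let \(g_0=\sigma_1+\cO(\epsilon)\), and write \(\Phi=(\Phi_1,\Phi_2)\). The function
\[
\Gamma(\phi,y)=\Phi_2(\phi,g_0(\phi)+y)-(\Phi_*g_0)\big(\Phi_1(\phi,g_0(\phi)+y)\big)
\]
vanishes at \(y=0\), so \(\Gamma=y\,c(\phi,y)\) with \(c=1+\cO(h)\). For a small function \(u\), put
\[
F_u(\phi)=\Phi_1(\phi,g_0(\phi)+u(\phi)),\qquad c_u(\phi)=c(\phi,u(\phi)).
\]
Since \(\det D\Phi=1\), we have \(c_0=1/F_0'\). By construction,
\begin{equation}\label{eq:L}
\Phi_*(g_0+u)-\Phi_*g_0=\cL_uu,\qquad\text{where}\quad \cL_uz=(c_uz)\circ F_u^{-1}.
\end{equation}
If \(\|u\|_{C^r}\leq\epsilon\), then, in the \(C^r\) norm,
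\begin{equation}\label{eq:coef}
F_u=\id+ha+\cO(h\epsilon),\qquad c_u=1-ha'+\cO(h\epsilon).
\end{equation}
If \(u=\cO(\epsilon)\), these estimates hold for all derivatives. We write
\[
\Delta(u)=\cG(g_0+u)-\cG(g_0)=u-\cL_uu.
\]
Area preservation implies that \(\int\Delta(u)=0\) when \(u\) has compact support.

The same considerations apply near a function \(\tilde g_0=\sigma_2+\cO(\epsilon)\), with \(b\) in place of \(a\), and define \(\tilde\Delta\). They also apply to \(\Phi^{-1}\) near the graph of \(\Phi_*\tilde g_0\), with \(-b\) in place of \(a\). In this last case we write
\[
(\Phi^{-1})_*(\Phi_*\tilde g_0+y)-\tilde g_0=\cM_yy.
\]

\paragraph{Step 1: confining the defect.}
Using a fixed cut-off function, modify \(\sigma_1\) near \(\phi=0\) so that its graph coincides there with the local stable manifold of \(P_0\). Call the result \(g^-\). By Theorem~\ref{th:conv}, \(g^-=\sigma_1+\cO(\epsilon)\). The function \(\gamma^-=\cG(g^-)\) vanishes near \(0\) and is \(\cO(h\epsilon)\) by \eqref{eq:Gsmall}.

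Hence \(S_{\gamma^-}\circ\Phi\) is consistent and agrees with \(\Phi\) near \(P_0\). By Theorem~\ref{th:conv} and Subsection~\ref{sub:dyn}, its unstable manifold at \(P_0\) contains the graph of a function \(\tilde g^-=\sigma_2+\cO(\epsilon)\), defined from \(P_0\) to beyond the right end of \(J\). Invariance gives \(\cG(\tilde g^-)=\gamma^-=\cG(g^-)\).

At the other end we exchange the roles of the curves. Modify \(\sigma_2\) near \(\pi\) into a function \(\tilde g^+\) whose graph coincides there with the local unstable manifold of \(P_1\), and set \(\gamma^+=\cG(\tilde g^+)\). The stable manifold of \(P_1\) for \(S_{\gamma^+}\circ\Phi\) provides a function \(g^+=\sigma_1+\cO(\epsilon)\), defined from beyond the left end of \(J\) to \(P_1\), with \(\cG(g^+)=\cG(\tilde g^+)\).

Join \(g^-\) to \(g^+\), and \(\tilde g^-\) to \(\tilde g^+\), by a fixed partition of unity whose transition takes place in a compact subinterval of \((\phi_1,\phi_2)\). The resulting functions \(g_0=\sigma_1+\cO(\epsilon)\) and \(\tilde g_0=\sigma_2+\cO(\epsilon)\) satisfy Item 1 of the theorem. The defect
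\[
e=\cG(g_0)-\cG(\tilde g_0)
\]
is \(\cO(h\epsilon)\) and is supported in a fixed compact subinterval of \((\phi_1,\phi_2)\). The two graphs join the same fixed points, and \(\Phi\) preserves the signed area between them. Therefore \(\int e=0\).

\paragraph{Step 2: making the defect small.}
Suppose that \(e=\cO(h\epsilon^M)\) with \(M\geq1\), and set
\[
u(\phi)=-\frac{1}{h\,a(\phi)}\int_{-\infty}^\phi e .
\]
This function is \(\cO(\epsilon^M)\) and is supported in the convex hull of the support of \(e\). By \eqref{eq:L} and \eqref{eq:coef},
\[
\Delta(u)=h(au)'+\cO(h\epsilon^{M+1})=-e+\cO(h\epsilon^{M+1}).
\]
Replacing \(g_0\) by \(g_0+u\) thus increases \(M\) by one. It keeps \(\int e=0\) and enlarges the support by at most \(\cO(h)\). After finitely many repetitions we may assume that
\begin{equation}\label{eq:esmall}
e=\cO(h^{r+3}).
\end{equation}
From now on \(g_0\) and \(\tilde g_0\) are fixed. It remains to find smooth \(u,\tilde u\), supported in the interior of \(J\) and of size \(\cO(\epsilon)\) in \(C^r\), such that
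\begin{equation}\label{eq:goal}
\tilde\Delta(\tilde u)=e+\Delta(u).
\end{equation}
Indeed, \(g=g_0+u\) and \(\tilde g=\tilde g_0+\tilde u\) then have all the required properties.

\paragraph{Step 3: the loop.}
Fix a smooth function \(\chi:\R\to[0,1]\), equal to \(0\) on \((-\infty,0]\) and to \(1\) on \([1,\infty)\). With \(h_1=hb(\phi_1)\) and \(h_2=ha(\phi_2)\), define
\[
\chi_l(\phi)=\chi\big((\phi-\phi_l)/h_l\big),\qquad W_l=[\phi_l,\phi_l+3h_l],\qquad l=1,2.
\]
For \(v=a\) or \(v=b\), we measure functions on \(J\) by
\[
|z|_{i,v}=\sup_J\,h^iv^{i+1}|z^{(i)}|,\qquad \|z\|_v=\max_{0\leq i\leq r}|z|_{i,v}.
\]
Set \(\eta=h^{r+1}\). If \(\|z\|_v=\cO(\eta)\), then \(\|z\|_{C^r}=\cO(h)\), which is less than \(\epsilon\) for \(\epsilon\) small.

These norms are adapted to the dynamics. Suppose that \eqref{eq:coef} holds, and drop the subscript \(u\). Then
\[
(\cL z)^{(i)}\circ F=c\,(F')^{-i}z^{(i)}+\sum_{l<i}\cO(h)z^{(l)},\qquad 0\leq i\leq r.
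\]
Moreover, each of \(F'\), \(1/c\) and \((a\circ F)/a\) equals \(1+ha'+\cO(h\epsilon)\). Hence
\[
|\cL z|_{i,a}\leq(1+\cO(h\epsilon))|z|_{i,a}+\cO(h^2)\|z\|_a .
\]
An orbit crosses \(J\) in \(\cO(1/h)\) steps. By iteration, for \(z\) vanishing to the left of \(J\) and all \(n\geq0\),
\begin{equation}\label{eq:transport}
|\cL^nz|_{i,a}\leq2|z|_{i,a}+\cO(\epsilon)\|z\|_a.
\end{equation}
The corresponding estimates, in the \(b\)-norms, hold for the forward and backward operators near \(\tilde g_0\).

Let \(\mathcal B\) be the set of smooth functions \(\kappa\) supported in \(W_1\), with \(\int\kappa=0\) and \(\|\kappa\|_b\leq\eta\). We define a map \(\cN\) on \(\mathcal B\) in four stages.

(a) \emph{Propagate along the first curve.} Let \(u^*\) be the solution on \(J\) of \(\Delta(u^*)=\kappa\) that vanishes to the left of \(\phi_1\). The equation reads
\[
u^*(F_{u^*}(\phi))=c_{u^*}(\phi)u^*(\phi)+\kappa(F_{u^*}(\phi)).
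\]
It determines \(u^*\) smoothly on one interval \([\phi,F_{u^*}(\phi)]\) after another, using only values already found. As long as those values satisfy \(\|u^*\|_{C^r}\leq\epsilon\), we may apply \eqref{eq:transport} to
\begin{equation}\label{eq:sum}
u^*=\sum_{n\geq0}\cL^n\kappa,\qquad \cL=\cL_{u^*}.
\end{equation}
An orbit of \(F=F_{u^*}\) has at most \(4N\) points in \(W_1\), so at most \(4N\) terms are nonzero at any point. On \(W_1\) the ratio \(a/b\) tends to \(1/N\), so \(|\kappa|_{i,a}\leq2N^{-i-1}\|\kappa\|_b\). Therefore
\begin{equation}\label{eq:ustar}
|u^*|_{i,a}\leq17N^{-i}\|\kappa\|_b,\qquad 0\leq i\leq r.
\end{equation}
This implies \(\|u^*\|_{C^r}\leq\epsilon\) on the next interval, so by induction \eqref{eq:ustar} holds on all of \(J\).

To improve the case \(i=0\), take \(\phi\) to the right of \(W_1\). The preimages under \(F^n\) of \([\phi,F(\phi))\), \(n\geq0\), are disjoint and cover \(W_1\). Change variables in each term of \eqref{eq:sum}, and use \(cF'=1+\cO(h\epsilon)\), to obtain
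\[
\int_\phi^{F(\phi)}u^*=\int\kappa+\cO(\epsilon)\int|\kappa|=\cO(h\epsilon)\|\kappa\|_b.
\]
Together with the case \(i=1\) of \eqref{eq:ustar}, this gives \(a|u^*|\leq35N^{-1}\|\kappa\|_b\) within distance \(3h_2\) of \(\phi_2\). Thus the restriction of \(u^*\) to that interval has \(a\)-norm at most \(35N^{-1}\|\kappa\|_b\).

(b) \emph{Cut off in the second window.} Set
\[
u=(1-\chi_2)u^*,\qquad \hat\kappa=\Delta(u)-\kappa.
\]
Then \(\hat\kappa\) is supported in \(W_2\), where it equals \(u-\cL_uu\), and \(\int\hat\kappa=0\). On \(W_2\) the ratio \(a/b\) tends to \(1\). Leibniz's rule and the one-step estimate give
\begin{equation}\label{eq:khat}
\|\hat\kappa\|_b\leq C_rN^{-1}\|\kappa\|_b.
\end{equation}

(c) \emph{Propagate backwards along the second curve.} Let \(\tilde u^*\) be the solution on \(J\) of \(\tilde\Delta(\tilde u^*)=e+\hat\kappa\) that vanishes to the right of \(W_2\). Equivalently, \(\tilde u^*=\cM_yy\) with \(y=\tilde u^*-e-\hat\kappa\). This is an explicit recursion from right to left, and
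\[
\tilde u^*=-\sum_{n\geq1}\cM_y^n(e+\hat\kappa).
\]
Each orbit has at most four points in \(W_2\). The induction used in (a), together with \eqref{eq:esmall}, shows that
\begin{equation}\label{eq:utilde}
\|\tilde u^*\|_b\leq C_r\|\hat\kappa\|_b+\cO(h^{r+2}).
\end{equation}

(d) \emph{Cut off in the first window.} Set
\[
\tilde u=\chi_1\tilde u^*,\qquad \cN\kappa=\tilde\Delta(\tilde u)-e-\hat\kappa.
\]
As in (b), \(\cN\kappa\) is supported in \(W_1\), has zero integral and satisfies \(\|\cN\kappa\|_b\leq C_r\|\tilde u^*\|_b\).

Combining this with \eqref{eq:khat} and \eqref{eq:utilde}, we find
\[
\|\cN\kappa\|_b\leq C_rN^{-1}\|\kappa\|_b+\cO(h\eta).
\]
We now fix \(N\geq\max(2C_r,2^{13})\), with \(C_r\) the constant in this inequality. For all small \(\epsilon\), \(\cN\) maps \(\mathcal B\) into itself. If \(\cN\kappa=\kappa\), then
\[
\tilde\Delta(\tilde u)=e+\hat\kappa+\kappa=e+\Delta(u),
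\]
which is \eqref{eq:goal}.

\paragraph{Step 4: a smooth fixed point.}
Keep \(\epsilon\) small and fixed, and let \(\nu>r\). For any graph \(g\), put \(F(\phi)=\Phi_1(\phi,g(\phi))\). The slope of the image is a fractional linear function of \(g'\) with determinant \(\det D\Phi=1\) and denominator \(F'\). Differentiating repeatedly gives
\begin{equation}\label{eq:top}
(\Phi_*g)^{(\nu)}\circ F=(F')^{-\nu-1}g^{(\nu)}+Q_\nu(\phi,g,\dots,g^{(\nu-1)}),
\end{equation}
with \(Q_\nu\) smooth as long as \(F'>0\). The same is true for \(\Phi^{-1}\).

The stages (a)--(d) involve a bounded number of such transforms, additions and multiplications by cut-off functions. By induction on the order, the \(C^{\nu-1}\) norms of all the functions they produce are bounded in terms of \(\|\kappa\|_{C^{\nu-1}}\). We may therefore follow the \(\nu\)-th derivatives modulo terms bounded in that way.

By \eqref{eq:coef}, \((F^n)'\) differs from \((a\circ F^n)/a\) by a factor between \(1/2\) and \(2\) along orbits in \(J\). The same holds on the second curve, with \(b\). According to \eqref{eq:top}, transport along an orbit thus multiplies the weighted \(\nu\)-th derivative by at most \(2^{\nu+1}\). Also, \(a/b\leq2/N\) on \(W_1\) and \(b/a\leq2\) on \(W_2\). Modulo lower-order terms, the four stages give
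\begin{align*}
|u^*|_{\nu,a}&\leq4N(4/N)^{\nu+1}|\kappa|_{\nu,b},&
|\hat\kappa|_{\nu,b}&\leq2\cdot4^{\nu+1}|u^*|_{\nu,a},\\
|\tilde u^*|_{\nu,b}&\leq4\cdot2^{\nu+1}|\hat\kappa|_{\nu,b},&
|\cN\kappa|_{\nu,b}&\leq2\cdot2^{\nu+1}|\tilde u^*|_{\nu,b}.
\end{align*}
The product of the four factors is \(64N(64/N)^{\nu+1}\), which is less than \(1/2\) because \(N\geq2^{13}\) and \(\nu\geq2\). Hence, for some nondecreasing functions \(\Theta_\nu\),
\[
|\cN\kappa|_{\nu,b}\leq\tfrac12|\kappa|_{\nu,b}+\Theta_\nu\big(\|\kappa\|_{C^{\nu-1}}\big),\qquad \kappa\in\mathcal B,\quad \nu>r.
\]
We may then choose \(R_{r+1},R_{r+2},\dots\) successively so that \(\cN\) maps the set
\[
\{\kappa\in\mathcal B:\ |\kappa|_{\nu,b}\leq R_\nu\text{ for all }\nu>r\}
\]
into itself. This set is nonempty, convex and compact in \(C^\infty\).

The map \(\cN\) is continuous on it. Indeed, along a convergent sequence of functions \(\kappa\), the corresponding \(u^*\) and \(\tilde u^*\) are bounded in \(C^\infty\), and their limit points solve the limiting recursions, whose solutions are unique. The Schauder--Tychonoff theorem provides a fixed point, and the proof is complete.

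\subsection{Proof of Theorem~\ref{th:plane}}

Apply Theorem~\ref{th:closing} to \(\Phi=T^2\) from Theorem~\ref{th:cons}, and let \(\gamma=\cG(g)=\cG(\tilde g)\). By Item 1 of Theorem~\ref{th:closing}, \(\gamma\) vanishes near the ends of \(I\). Extend it by zero to the complementary arc \(I'\) of \(\R/2\pi\mathbb Z\), and define the smooth function
\[
\ell=\ell_0+\epsilon\gamma .
\]
In the scaled variables \(T_\ell\) is \(S_\gamma\circ T\).

The map \(T\) commutes with \(\Phi\) and is \(\cO(\epsilon)\)-close to the involution \((\phi,s)\mapsto(\phi+\pi,-s)\). It therefore exchanges \(P_0\) and \(P_1\), and preserves their stable and unstable manifolds. Let \(C\) be the graph of \(g\). Then \(T(C)\) is the graph over \(I'\) of a function that is \(\cO(\epsilon)\)-close to \(\sigma_1\) in \(C^r\). Near each \(P_l\), the set \(C\cup T(C)\) is the local stable manifold. Hence this set is a \(C^\infty\) graph over the whole circle. It is invariant, because
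\[
S_\gamma T(C)=T(C),\qquad S_\gamma T\big(T(C)\big)=S_\gamma\Phi(C)=C.
\]
The same argument applies to \(\tilde g\), with unstable manifolds.

In the original variables, \(T_\ell\) thus has two smooth, \(2\pi/m\)-periodic invariant graphs
\begin{equation}\label{eq:pp}
p=t_*+\epsilon\sigma_1(-m\theta)+\cO(\epsilon^2),\qquad \tilde p=t_*+\epsilon\sigma_2(-m\theta)+\cO(\epsilon^2),
\end{equation}
with the remainders measured in \(C^r\). The curves \(e^{i\theta}(1+ip(\theta))\) and \(e^{i\theta}(1+i\tilde p(\theta))\) are \(C^2\)-close to a circle of radius \(\sec\pi\rho>1\). They therefore bound convex bodies \(K\), \(L\) of positive curvature, with \(D\) in their interiors, \(p_K=p\) and \(p_L=\tilde p\). By Proposition~\ref{prop:basic}, \(\ell_K=\ell=\ell_L\). Along the orbit of \(P_0\), each pair of steps advances \(\theta\) by exactly \(4\pi\rho\), so both rotation numbers equal \(\rho\).

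Finally, \(\int p=\int\tilde p\) by Property 3 of Proposition~\ref{prop:basic}. The same property and \eqref{eq:pp} then give
\[
\operatorname{area}K-\operatorname{area}L=\frac12\int_0^{2\pi}\big[(p-t_*)^2-(\tilde p-t_*)^2\big]=\frac{3\pi}{2}\epsilon^2+\cO(\epsilon^3),
\]
which is positive for small \(\epsilon\).

\subsection{Proof of Theorem~\ref{th:four}}

It is known that, for bodies of revolution in \(\R^4\), conditions on sections become local after one differentiation; see \cite{NRZ,HR}. We derive the form that we need.

\paragraph{Reduction to the plane.}
Let \(K=\{(x,y):|y|\leq\varrho(x)\}\) be a planar convex body symmetric about the \(x\)-axis, and let
\[
\widehat K=\{(x,Y)\in\R\times\R^3:(x,|Y|)\in K\}.
\]
By rotational symmetry it suffices to consider the hyperplanes \(x\cos\theta+Y_1\sin\theta=1\), \(0\leq\theta\leq\pi\). Let \(V(\theta)\) be the volume of the corresponding section. For \(0<\theta<\pi\), put \(y_\theta(x)=(1-x\cos\theta)/\sin\theta\). Slicing at constant \(x\) gives
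\[
V(\theta)\sin\theta=\pi\int(\varrho^2-y_\theta^2)_+\,dx=2\pi\iint_{K\cap\{x\cos\theta+y\sin\theta\geq1\}}y\,dx\,dy .
\]
The double integral vanishes at \(\theta=0\). Its derivative is the integral of \(ty=t(\sin\theta+t\cos\theta)\) along the chord, that is,
\[
\lambda_K(\theta)=G(\theta,p_K(\theta))-G(\theta,-q_K(\theta)),\qquad G(\theta,t)=\tfrac12t^2\sin\theta+\tfrac13t^3\cos\theta .
\]
This is an even function of \(\theta\). Since \(V\) is continuous, it is enough to find distinct symmetric bodies \(K\), \(L\) with \(\lambda_K=\lambda_L\).

\paragraph{The return map.}
For a given function \(\lambda\), the iteration that replaces \eqref{eq:it1}--\eqref{eq:it2} is
\begin{equation}\label{eq:it4}
\theta'=\theta+2\arctan t,\qquad G(\theta',t')=G(\theta',-t)+\lambda(\theta').
\end{equation}
We use it for \(t\) near \(1\) and \(\theta\) near the multiples of \(\pi/2\). There \(\partial_tG\neq0\), so the map is well defined and \(z=G(\theta,t)-G(\theta,1)\) may replace \(t\) as a coordinate. By \eqref{eq:two}, the partial derivatives in \(t\) of \(G(\theta,t)\) and of \(G(\theta',-t)\), at fixed \(\theta\) and \(\theta'\) respectively, both equal \(ty\). Hence \eqref{eq:it4} preserves \(d\theta\wedge dz\).

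Take first \(\lambda=\frac23\cos\theta\), which corresponds to the circle \(t=1\) of radius \(\sqrt2\). With \(\beta(\theta)=1/(\sin\theta+\cos\theta)\), a step has the Taylor expansion
\[
\theta'=\theta+\tfrac\pi2+\beta(\theta)z+\cO(z^2),\qquad z'=z-\tfrac12\beta'(\theta)z^2+\cO(z^3).
\]
Since \(\beta(\theta+\pi)=-\beta(\theta)\), the leading terms cancel between steps half a turn apart. By area preservation, four steps give
\[
\theta\mapsto\theta+2\pi+3A_0(\theta)z^2+\cO(z^3),\qquad z\mapsto z-A_0'(\theta)z^3+\cO(z^4)
\]
for some smooth \(A_0\).

To find \(A_0(0)\), write \(t_k=1+\tau_k\) and start from \(\theta_0=0\), \(\tau_0=\tau\), so that \(z=\tau+\cO(\tau^2)\). Up to cubic terms, \eqref{eq:it4} reads \(\theta_{k+1}=\theta_k+\frac\pi2+\tau_k-\frac12\tau_k^2\) and
\[
\big(\tau_{k+1}-\tau_k+\tfrac12\tau_{k+1}^2-\tfrac12\tau_k^2\big)\sin\theta_{k+1}
+\big(\tau_{k+1}+\tau_k+\tau_{k+1}^2+\tau_k^2\big)\cos\theta_{k+1}=0.
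\]
To the same order, we obtain successively
\[
\tau_1=\tau+2\tau^2,\qquad \tau_2=-\tau,\qquad \tau_3=-\tau-2\tau^2,\qquad \theta_4=2\pi-2\tau^2.
\]
Thus \(A_0(0)=-2/3\). Fix small numbers \(0<\theta_-<\theta_+\) such that \(A_0<0\) on \(U=[\theta_-,\theta_+]\).

Put \(z=\epsilon s\), and modify \(\lambda\) by adding
\[
\epsilon^3v(\theta)\ \text{ near }U,\qquad \epsilon^2w(\theta-\tfrac\pi2)\ \text{ near }U+\tfrac\pi2,\qquad -\epsilon^2w(\theta-\pi)\ \text{ near }U+\pi.
\]
The last two terms conjugate the second step by the shear \(s\mapsto s+\epsilon w\). The four-step return map near \(U\) is then the identity, plus \(h\) times the Hamiltonian vector field of
\[
A_0(\theta)s^3+\beta(\theta+\tfrac\pi2)\,w(\theta)\,s-\int^\theta v,
\]
plus \(\cO(h\epsilon)\). Let \(\phi=\pi(\theta_+-\theta)/(\theta_+-\theta_-)\), and choose \(w\) and \(v\) so that this Hamiltonian equals \(A_0\,(s^3+E_2(\phi)s-E_3(\phi))\). In the variables \((\phi,s)\), the return map is area-preserving and consistent with \eqref{eq:ode}, with
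\[
A=-\pi A_0/(\theta_+-\theta_-)>0 .
\]

\paragraph{The bodies.}
Apply Theorem~\ref{th:closing} with \(r=2\), and add \(\epsilon\cG(g)\) to \(\lambda\) near \(U\). The graph of \(g\) and its next three images form a cycle of four arcs under \eqref{eq:it4}, and so do those of \(\tilde g\). Corresponding arcs in the two cycles have common endpoints. They lie over common intervals \(U_k\) of \(\theta\), which tend to \(U+k\pi/2\), \(k=0,\dots,3\).

Transfer the arcs of the first cycle to the plane by \((\theta,t)\mapsto e^{i\theta}(1+it)\), and add their mirror images in the \(x\)-axis. As \(\epsilon\to0\), these eight arcs converge in \(C^2\) to arcs of the circle of radius \(\sqrt2\), with polar angles \(\pi/4+k\pi/2\pm U\). The limiting arcs are disjoint and are separated by angles less than \(\pi/2\). For small \(\epsilon\), joining consecutive arcs by straight segments therefore produces the boundary of a symmetric convex body \(K\) with \(D\) in its interior. The second cycle, with the same segments, produces a body \(L\neq K\).

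For \(\theta\in\bigcup U_k\), both endpoints of the chord lie on the cycle of arcs, and \eqref{eq:it4} gives \(\lambda_K(\theta)=\lambda(\theta)=\lambda_L(\theta)\). For \(-\theta\in\bigcup U_k\) the equality follows by evenness. For all other \(\theta\), both endpoints lie on the common segments. Hence \(\lambda_K=\lambda_L\), and \(\widehat K\), \(\widehat L\) are the required bodies.

\end{document}
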